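# Generic solutions of the cubic Schrödinger equation on the two-torus are unbounded in $H^s$ for $0<s<1/6$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<s<1/6$. We prove that for a dense $G_\delta$ set of data in $H^s(\mathbb T^2)$, the solution of the defocusing cubic nonlinear Schrödinger equation is unbounded in $H^s$. Its norm exceeds $\exp(c\sqrt{\log|t|})$ along a sequence of times. This completes, in this range of $s$, a program proposed by Hani. The main step shows that a resonant high-frequency packet keeps its own dynamics for a polynomially long time when it is added to an arbitrary trigonometric polynomial.

## 1. Introduction

Consider
$$i\partial_tU+\Delta U=|U|^2U,\qquad x\in\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2. \tag{NLS}$$
This equation defines a global flow $\Phi_t$ on $H^s$ for every $s>0$ [HK]. Bourgain [B3] asked whether it has unbounded orbits. Hani [H, §1] stated the expectation that, for $s>0$ and $s\ne1$, unbounded orbits "actually exist and are abundant". He proposed to prove this through *long-time strong instability*. This property holds near $\varphi$ if the forward orbit of every $H^s$-neighbourhood of $\varphi$ is unbounded. If it holds near a dense set of data, unbounded orbits are generic by Baire's theorem.

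### Previous results

* Long-time strong instability is known near zero, by Colliander, Keel, Staffilani, Takaoka and Tao [CKSTT], with time estimates by Guardia and Kaloshin [GK]. For $0<s<1$ it is also known near plane waves [H] and near certain small one-dimensional finite-gap tori [GHHMP].
* Chen [C] recently answered the existence question for every $s>1$, by constructing special solutions with $\|U(t)\|_{H^s}\to\infty$. For $s>2$ he obtains a solution with $\log\|U(t)\|_{H^s}\asymp\sqrt{\log t/\log\log t}$. His construction relies on the integrability of the one-dimensional equation.
* Unbounded orbits were known earlier for the resonant system [H] and on $\mathbb R\times\mathbb T^2$ [HPTV]. They are generic for the cubic Szegő equation [GG] and for the two-dimensional Euler equation [AS].

To my knowledge, genericity for (NLS) was open in every Sobolev space, and no unbounded orbit was known for any $s<1$.

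### New results

**Theorem 1.** *Let $0<s<1/6$. There are $c_*>0$ and a dense $G_\delta$ set $\mathcal G\subset H^s(\mathbb T^2)$ such that, for every $U_0\in\mathcal G$ and in both time directions,*
$$\limsup_{t\to\pm\infty}\ \exp\big(-c_*\sqrt{\log|t|}\big)\,\|\Phi_tU_0\|_{H^s}=\infty .$$

This follows from a quantitative instability result for smooth solutions.

**Theorem 2.** *Let $0<s<1/6$. There is $c_*>0$ with the following property. For every trigonometric polynomial $\varphi$ and every sufficiently large integer $N$, there are a trigonometric polynomial $\psi_N$ and a time $t_N=N^{2s+o(1)}$ such that*
$$\|\psi_N\|_{H^s}\le e^{-2c_*\sqrt{\log N}},\qquad \|\Phi_{t_N}(\varphi+\psi_N)\|_{H^s}\ge e^{2c_*\sqrt{\log N}} .$$

Thus long-time strong instability holds near *every* point of $H^s$. No smallness, integrability or linear stability of the background is assumed. In particular, no locally bounded conserved quantity controls the $H^s$ norm, in contrast with the equation on the circle [KVZ].

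The restriction $s<1/6$ comes from the method, and I do not prove genericity for larger $s$.

### Method

The starting point is the idea behind Wang's blow-up construction for the periodic Zakharov system [W, Part II]. To an arbitrary smooth solution he adds a small resonant packet at a very high frequency. Its frequencies point in directions that are nonresonant with the low frequencies, so the packet evolves as if it were alone. The operation can then be repeated indefinitely.

In [W] the packet acts in a time independent of its frequency, and a stability theorem controls the whole solution. For (NLS), a packet at frequency $N$ that is small in $H^s$ needs time about $N^{2s}$. An unstable background can be tracked only for time $O(\log N)$. Moreover, the background can amplify other high modes much faster than the packet evolves.

We therefore do not track the background. We control only its energy, and we prove that the solution remains exponentially concentrated in frequency near a sparse lattice. The dangerous modes are far from this lattice, so they stay too small to matter. The growth rate comes from a construction of resonant sets of polynomial size in which every frequency takes part in only boundedly many resonant pair creations.

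### Quoted results

The proof uses three known results.

**(Q1)** [HK] (NLS) is globally well-posed in $H^s(\mathbb T^2)$ for $s>0$. In particular, each $\Phi_t$ is continuous on $H^s$. Smooth data give global smooth solutions [B1].

**(Q2)** [B1] If $\hat F$ is supported in $|n|\le M$, with $M\ge1$, then $\|e^{it\Delta}F\|_{L^4([0,2\pi]\times\mathbb T^2)}\le C_\epsilon M^\epsilon\|F\|_{L^2}$ for every $\epsilon>0$.

**(Q3)** ([GK, Theorem 3]; see also [GHP, Theorem 2.8] for the uniformity of the constants.) There are $\eta,C_0>0$ such that, for all large $g$, the toy model of [CKSTT],
$$i\dot b_j=-|b_j|^2b_j+2\bar b_j(b_{j-1}^2+b_{j+1}^2),\qquad 1\le j\le g,\quad b_0=b_{g+1}=0, \tag{1.1}$$
has a solution with $\sum|b_j|^2=1$ and
$$|b_j(0)|\le e^{-\eta g}\ \ (j\ne3),\qquad |b_{j_*}(\tau)|\ge\tfrac12,$$
for some $j_*\ge g-2$ and some $0<\tau\le C_0g^2$. (The references use the complex conjugate equation.)

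### Notation

The torus has measure one. We write $\|u\|$ for the $L^2$ norm, $(u,w)=\int u\bar w$, $\|u\|_{\mathbb A}=\sum_n|\hat u(n)|$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The $\ell^p$ norm of a sequence is $\|\cdot\|_p$. We identify $\mathbb Z^2$ with $\mathbb Z[i]$, so $zk$ is a complex product, while $k\cdot m$ is the real scalar product.

## 2. Reduction to two propositions

A finite set $\Lambda\subset\mathbb Z^2\setminus\{0\}$ is **$D$-admissible** if it lies in a lattice $\Gamma\subset\mathbb Z^2$ and the following hold.

* **(A1)** If three distinct points of $\Lambda$ form a right angle, the fourth vertex of the rectangle is in $\Lambda$.
* **(A2)** For every $q\in\mathbb R^2$, at most $D$ pairs $(k,k')\in(\Lambda\setminus\{q\})^2$ satisfy $(k-q)\cdot(k'-q)=0$.
* **(A3)** No element of $\Lambda$ is a sum of two nonzero orthogonal vectors of $\Gamma$. For $k,k'\in\Lambda$ we have $k\cdot k'\neq0$ and $k+k'\notin\Lambda\cup\{0\}$.

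A condition like (A3) appears in [H]. The *resonant system* on $\Lambda$ is
$$i\dot c_k=-|c_k|^2c_k+\sum c_{k_1}\bar c_{k_2}c_{k_3}. \tag{2.1}$$
The sum is over triples of distinct points of $\Lambda$ with $k_1-k_2+k_3=k$ and a right angle at $k_2$.

**Proposition 3 (packets).** *There is an absolute constant $D$ such that, for $0<s<1/2$, there are $\eta_1,C_1>0$ with the following property. For every large $g$ there are a $D$-admissible set $\Lambda\subset\{|k|\le e^{C_1g}\}$, a time $\tau\in[C_1^{-1},C_1g^2]$, and a solution of (2.1) with $|c_k|\le1$, such that $I(t)=(\sum_k|k|^{2s}|c_k(t)|^2)^{1/2}$ satisfies*
$$1\le I(0)\le e^{C_1g},\qquad I(\tau)\ge e^{\eta_1g}I(0).$$

**Proposition 4 (persistence).** *Given $0<\gamma<1/6$ and $D$, there is $\kappa\in(0,\gamma)$ with the following property. Let $\varphi$ be a trigonometric polynomial, let $N\geq N_0(\varphi,\gamma,D)$ be an integer, and put $P=N^\kappa$. Then there is $z\in\mathbb Z[i]$ with $N\le|z|\le3N$ for which the following holds.*

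*Let $\Lambda\subset\{|k|\le P\}$ be $D$-admissible. Let $(c_k)$ solve (2.1) on $[0,\tau]$, with $|c_k|\le1$ and $\tau\le\log P$. Let $N^{-1/6+\gamma}\le a\le1$. Then the solution of (NLS) with*
$$U(0)=\varphi+a\sum_{k\in\Lambda}c_k(0)e^{i(zk)\cdot x}$$
*satisfies*
$$\Big(\sum_{k\in\Lambda}\big(|\hat U(t,zk)|-a|c_k(a^2t)|\big)^2\Big)^{1/2}\le aN^{-1/2},\qquad 0\le t\le \tau/a^2 .$$

**Proof of Theorem 2.** Take $\gamma=(1/6-s)/2$ and $g=\lfloor(\kappa\log N/C_1)^{1/2}\rfloor$. The packet of Proposition 3 has $\tau\le\log P$ and $|k|\le e^{C_1g}=N^{o(1)}\le P$. Put
$$\varepsilon=e^{-\eta_1g/2},\qquad a=\frac{\varepsilon}{|z|^sI(0)}=N^{-s+o(1)},\qquad t_N=\frac{\tau}{a^2}=N^{2s+o(1)}.$$
Since $-1/6+\gamma=-s-\gamma$, Proposition 4 applies. The perturbation $\psi_N=U(0)-\varphi$ has $\|\psi_N\|_{H^s}\le2\varepsilon$, while
$$\|U(t_N)\|_{H^s}\ge a|z|^sI(\tau)-a|z|^sP^sN^{-1/2}\ge\varepsilon^{-1}-\varepsilon .$$
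Since $g\asymp\sqrt{\log N}$, the theorem follows, with $c_*$ independent of $\varphi$. ∎

**Proof of Theorem 1.** We use Hani's category argument. For $j\ge1$, let $O_j^\pm$ be the set of $U_0\in H^s$ such that
$$\|\Phi_tU_0\|_{H^s}>j\exp\big(c_*\sqrt{\log|t|}\big)\quad\text{for some $t$ with }\pm t>j.$$
These sets are open by (Q1). By Theorem 2, the closure of $O_j^+$ contains every trigonometric polynomial, so $O_j^+$ is dense. The symmetry $U(t)\mapsto\bar U(-t)$ shows that $O_j^-$ is dense. Take $\mathcal G=\bigcap_j(O_j^+\cap O_j^-)$. ∎

## 3. Proof of Proposition 3

We keep the product labelling of generations from [CKSTT], but place all frequencies by a single linear functional.

### 3.1. A configuration of squares

Let $e_0,e_1$ be the standard basis of $\mathbb C^2$, and put
$$h_0=\tfrac{e_0+e_1}2+i\,\tfrac{e_0-e_1}2,\qquad h_1=\tfrac{e_0+e_1}2-i\,\tfrac{e_0-e_1}2 .$$
Then $h_0,h_1$ is an orthonormal basis whose entries all have modulus $2^{-1/2}$.

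For $1\le j\le g$, let $\mathcal X_j\subset(\mathbb C^2)^{\otimes g}$ consist of the tensor products whose first $j$ factors lie in $\{h_0,h_1\}$ and whose other factors lie in $\{e_0,e_1\}$. Put $\mathcal X=\bigcup_j\mathcal X_j$. Each $\mathcal X_j$ is an orthonormal basis, and
$$|(\xi,\xi')|\le2^{-|j-j'|/2}\qquad(\xi\in\mathcal X_j,\ \xi'\in\mathcal X_{j'}). \tag{3.1}$$

A *family* consists of four elements of $\mathcal X$ that agree outside one slot $j\ge2$. It has two parents in $\mathcal X_{j-1}$ and two children in $\mathcal X_j$. Each element of $\mathcal X_j$ is a child in exactly one family if $j>1$, and a parent in exactly one family if $j<g$. A complex linear functional $\ell$ maps each family to a square in which the parents are opposite vertices.

**Lemma 5.** *Three distinct elements of $\mathcal X$ on a complex affine line belong to one family.*

*Proof.* Write $\xi''=\alpha\xi+\alpha'\xi'$ with $\alpha\alpha'\ne0$. The vectors $e_0,e_1,h_0,h_1$ are pairwise nonproportional. Suppose $\xi,\xi'$ differ in at least two slots. View tensors as matrices by separating one of these slots from the rest. Then $\xi''$ has rank two, which is impossible.

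So $\xi,\xi'$ agree outside one slot, and $\xi''$ agrees with them there. The three factors in that slot include an $e$ and an $h$. Hence all earlier factors are $h$'s and all later ones are $e$'s. ∎

Given a complex subspace $V$, call a pair of distinct elements $\xi,\xi'\in\mathcal X$ *$V$-special* if $\alpha\xi+\alpha'\xi'\in V$ for some $\alpha,\alpha'$ with $\alpha\alpha'\ne0$.

**Lemma 6.** *If $\dim V\le4$, the number of $V$-special ordered pairs is at most an absolute constant $D\ge4$.*

*Proof.* For $\dim V'\le5$, let $\mathcal A(V')$ be the set of $\xi\in\mathcal X$ whose orthogonal projection to $V'$ has norm at least $1/7$. By Parseval's identity, it contains at most $245$ elements of each $\mathcal X_j$. By (3.1) and Schur's test, its Gram matrix has norm at most an absolute constant $C$. Thus $\sum_{\xi\in\mathcal A(V')}|(y,\xi)|^2\le C|y|^2$ for all $y$. Summing over an orthonormal basis of $V'$ gives $|\mathcal A(V')|\le245C$.

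Now let $y=\alpha\xi+\alpha'\xi'\in V$, where by symmetry $|\alpha|\ge|\alpha'|>0$. Then
$$|(y,\xi)|\ge(1-2^{-1/2})|\alpha|\ge|y|/7.$$
So $\xi\in\mathcal A(V)$, and $\xi'\in\mathcal A(V+\mathbb C\xi)$. ∎

**Lemma 7.** *There is a nonzero polynomial of degree $M\le e^{Cg}$ in the real coordinates of $\ell$ such that, wherever it does not vanish:*

1. *$\ell$ is injective on $\mathcal X$;*
2. *every right angle in $\ell(\mathcal X)$ lies in the image of a family;*
3. *$\ell(\mathcal X)$ satisfies (A2).*

*Proof.* The polynomial will be a product of $O(|\mathcal X|^6)$ nonzero factors of bounded degree.

For (1), use the factors $|\ell(\xi-\xi')|^2$. For (2), use $\ell(\xi-\xi')\cdot\ell(\xi''-\xi')$ for all triples of distinct elements not in one family. These factors are nonzero because, by Lemma 5, the two differences are linearly independent over $\mathbb C$.

For (3), let $Z\subset\mathbb C^6$ be the set of $(x_1,x_1',x_2,x_2',x,x')$ with the following property: the circles with diameters $[x_1,x_1']$ and $[x_2,x_2']$ are distinct, and they have a common point $q\notin\{x,x'\}$ with $(x-q)\cdot(x'-q)=0$. By the Tarski–Seidenberg theorem, $Z$ is defined by sign conditions on a fixed finite list of real polynomials.

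Take three pairs $(\xi_1,\xi_1')$, $(\xi_2,\xi_2')$, $(\xi,\xi')$, each consisting of distinct elements of $\mathcal X$. Suppose that the third is not $V$-special, where $V=\operatorname{span}(\xi_1,\xi_1',\xi_2,\xi_2')$. We claim that the set of $\ell$ mapping this sextuple into $Z$ has measure zero.

Fix $\ell|_V$. There are at most two possible points $q$. For each of them, $F=\ell\xi-q$ and $F'=\ell\xi'-q$ are complex affine functions on the space of extensions of $\ell|_V$. Suppose that the set $\{FF'\ne0,\ \operatorname{Re}(\bar FF')=0\}$ has positive measure in this space. Then $\operatorname{Re}(\bar FF')$ vanishes identically. So $F'/F$ is meromorphic with imaginary values, and it equals a constant $i\lambda\neq0$. Hence $\ell(\xi'-i\lambda\xi)$ is the same for all extensions, which means that $\xi'-i\lambda\xi\in V$. This is a contradiction, and Fubini's theorem proves the claim.

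A null set defined by sign conditions lies in the union of the zero sets of those defining polynomials that do not vanish identically. Include these polynomials as factors, for all such sextuples.

Finally, fix $q$ and consider the pairs counted in (A2). Each is a diameter of a circle through $q$. If two of these circles differ, all the pairs are special for the corresponding $V$, and Lemma 6 applies. If all the circles coincide, any two different diameters form a rectangle, and hence a family by (2). Two elements lie in at most one family, so there are then at most four ordered pairs. ∎

### 3.2. Placement in the lattice

Let $\ell_*$ be the functional giving the coefficient of $e_0^{\otimes g}$. Exactly $2^j$ elements of $\mathcal X_j$ have $|\ell_*\xi|=2^{-j/2}$, and $\ell_*$ vanishes on the others.

Put $Y_0=4^gM$. Choose a positive multiple $Y$ of $2^g$ with
$$Y^{2s}\ge2^{g+1}(Y_0+1)^{2s},\qquad Y\le e^{C_sg}.$$
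A nonzero polynomial of degree $M$ cannot vanish on a product grid with $M+1$ values in each coordinate. Hence Lemma 7 applies to some $\ell=Y\ell_*+\ell'$, where the coordinates of $\ell'$ have real and imaginary parts in $2^g\{0,\dots,M\}$. For $\xi\in\mathcal X$ we then have
$$\ell\xi\in\mathbb Z[i],\qquad |\ell'\xi|\le Y_0,\qquad |\ell\xi|\le H:=Y+Y_0.$$

Let $p=(1,H+2)$, and choose a prime $Q$ with $|p|^2<Q\le2|p|^2$. Define
$$\Lambda_j=p+Q\,\ell(\mathcal X_j),\qquad\Lambda=\bigcup_j\Lambda_j,\qquad\Gamma=\mathbb Zp+Q\mathbb Z^2 .$$
All these frequencies are nonzero and have size at most $e^{C_1g}$. Lemma 7 gives (A1) and (A2).

We check (A3). Modulo $Q$ we have $k\cdot k'\equiv|p|^2\not\equiv0$ and $k+k'\equiv2p\not\equiv0,p$. Next suppose that $k=q+q'$, with $q,q'\in\Gamma$ orthogonal. Then $q\equiv np$ and $q'\equiv(1-n)p$ for some integer $n$, so $n(1-n)\equiv0$. After exchanging $q$ and $q'$ if necessary, $q=Qy$ with $y\in\mathbb Z^2$, and $q'\equiv p$. Thus $y\cdot p\equiv0$. Since $|y|\le|k|/Q\le H+1$, we have $|y\cdot p|<Q$. Therefore $y_1+(H+2)y_2=0$, which forces $y=0$.

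### 3.3. The solution

The only rectangles in $\Lambda$ are the families. So $c_k=b_j$ for $k\in\Lambda_j$ solves (2.1) whenever $b$ solves (1.1). Take $b$ and $\tau$ from (Q3). Since $|\dot b_j|\le5$, the time $\tau$ is bounded below.

Because $2s\le1$, we have $\big||x|^{2s}-|y|^{2s}\big|\le|x-y|^{2s}$. The choice of $Y$ therefore gives
$$\Big|(QY)^{-2s}\sum_{k\in\Lambda_j}|k|^{2s}-2^{j(1-s)}\Big|\le\frac12 .$$
Consequently
$$I(0)^2\le C(QY)^{2s}\big(1+e^{-2\eta g}2^{g(1-s)}\big),\qquad I(\tau)^2\ge C^{-1}(QY)^{2s}2^{g(1-s)} .$$
Also $I(0)^2\ge\sum_k|c_k(0)|^2=2^g$. This proves Proposition 3. ∎

## 4. Proof of Proposition 4

### 4.1. Parameters

Put
$$B=N^{\gamma/2},\qquad L=Ba^{-2},\qquad R=BL,\qquad T=\tau a^{-2}.$$
We write $X\lesssim Y$ for $X\le CY$, and $X\lessapprox Y$ for $X\le P^CY$ when $N$ is large. In both cases $C$ depends only on $\gamma$ and $D$, and not on $\kappa$ or $\varphi$. Only finitely many such exponents occur. We fix $\kappa$ so small that every $P^C$ below is at most $B^{1/2}$.

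Powers of $\log N$, the cardinality of $\Lambda$, and constants depending on $\varphi$ are all $\lessapprox1$. The hypotheses give
$$T+1\lessapprox a^{-2}=L/B,\qquad e^{Ca^2T}\lessapprox1,\qquad N\ge B^{12}a^{-6}=B^6R^3. \tag{4.1}$$
The last inequality is the source of the exponent $1/6$.

### 4.2. A nonresonant direction

The next lemma is a quantitative replacement for the irrational directions used in [W].

**Lemma 8.** *There is $z\in\mathbb Z^2\cap[N,2N)^2$ such that, for all $q\in\mathbb Z^2$ with $0<|q|\le2P$,*
$$\sum_{0<|m|\le N}\frac1{|m|}\bigg(\frac1{\langle (zq)\cdot m\rangle}+\sum_{|n|\le N}\frac1{\langle n\rangle^2\,\langle(zq+m-n)\cdot m\rangle}\bigg)\lessapprox\frac1N . \tag{4.2}$$

*Proof.* We have $(zq)\cdot m=z\cdot l$, where $l=\bar qm\neq0$. Let $\gcd(l)$ be the greatest common divisor of the coordinates of $l$. Each equation $z\cdot l=j$ has $O(1+N\gcd(l)/|l|)$ solutions in the square. Hence, uniformly in $j_0\in\mathbb Z$, the average over $z$ of $\langle z\cdot l+j_0\rangle^{-1}$ is
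$$\lesssim\Big(\frac1{N^2}+\frac{\gcd(l)}{N|l|}\Big)\log N .$$
The map $m\mapsto l$ is injective, and $|m|^{-1}\le2P|l|^{-1}$. Moreover,
$$\sum_{0<|m|\le N}\frac1{|m|}\lesssim N,\qquad\sum_{0<|l|\le N^2}\frac{\gcd(l)}{|l|^2}\lesssim\log^2N,\qquad\sum_{|n|\le N}\langle n\rangle^{-2}\lesssim\log N .$$
So the left side of (4.2), summed over $q$, has average $\lessapprox1/N$. ∎

### 4.3. A truncated equation

Let
$$\mathcal F=\{zk+m:\ k\in\Gamma,\ m\in\mathbb Z^2,\ |m|+|k|/a\le R^2\}.$$
Since $R^2\le N^{2/3}$, each $n\in\mathcal F$ has a unique such representation, and $|n|\le N^2$. Put
$$d(n)=|m|+|k|/a .$$

A *quadruple* means $(n_1,n_2,n_3,n_4)\in\mathcal F^4$ with
$$n_1+n_3=n_2+n_4,\qquad\{n_1,n_3\}\cap\{n_2,n_4\}=\emptyset.$$
Write $n_j=zk_j+m_j$ and $d_j=d(n_j)$. As $4R^2<|z|$, the additive relation holds separately for the $k_j$ and for the $m_j$. So each $d_j$ is at most the sum of the other three. Set
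$$\Omega=|n_1|^2-|n_2|^2+|n_3|^2-|n_4|^2=-2(n_1-n_2)\cdot(n_3-n_2),$$
and let $\nu\in\mathbb Z$ be the same expression in the $k_j$. Then
$$|\Omega|\ge N^2/2\quad\text{if $\nu\ne0$ and either }\ \max_j|k_j|\le3P\ \text{ or }\ |k_2|,|k_4|\le P. \tag{4.3}$$
Indeed, in the first case $\Omega=|z|^2\nu+O(NPR^2)$. If only the second case holds, then $|k_1|$ or $|k_3|$ exceeds $3P$, and $\Omega\ge P^2|z|^2$.

Let $\mathcal N(u)=(|u|^2-2\|u\|^2)u$, and let $\Pi$ be the Fourier projection to $\mathcal F$. We study the finite-dimensional equation
$$(i\partial_t+\Delta)u=\Pi\mathcal N(u),\qquad u=\Pi u,\qquad u(0)=U(0), \tag{4.4}$$
and return to (NLS) in §4.9. Equation (4.4) conserves $\|u\|$, so its solution is global. For $u=\Pi u$ and $n_4\in\mathcal F$,
$$\widehat{\mathcal N(u)}(n_4)=-|\hat u(n_4)|^2\hat u(n_4)+\sum\hat u(n_1)\overline{\hat u(n_2)}\hat u(n_3), \tag{4.5}$$
where the sum is over quadruples with last entry $n_4$.

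Let $\Pi_0$ project to $|n|\le R$, and let $\Pi_1$ project to the points of $\mathcal F$ with $k\ne0$. Decompose
$$u=f+v+r,\qquad f=\Pi_0u,\qquad v=a\sum_{k\in\Lambda}c_k(a^2t)e^{i((zk)\cdot x-|zk|^2t)} .$$
Thus $f$ is the background, $v$ is the packet, and $r(0)=0$. Put $S=f+v$. Its Fourier support lies in
$$\mathcal S=\{|n|\le R\}\cup z\Lambda .$$

### 4.4. The bootstrap

Let $\beta=20/\gamma$, so that $B^\beta=N^{10}$. Define the increasing weights
$$\rho(d)=d\,(d/L)^\beta e^{d/R},\qquad\omega(d)=(1+d)(1+d/L)^\beta e^{d/R}.$$
We regard them also as functions of $n\in\mathcal F$. They satisfy
$$\rho^2\le\min(1,d/L)\,\omega^2,\qquad(\rho^2)'\lesssim\omega^2/L, \tag{4.6}$$
$$\omega(d+d'+d'')\lesssim\omega(d)\,e^{(d'+d'')/R}\qquad(d',d''\le d). \tag{4.7}$$

Put $X(t)=\|\rho\hat u(t)\|_2$. Since $d\le P/a\le PL/B$ on $z\Lambda$, we have $X(0)\lessapprox B^{-\beta}$. Assume that on some interval $[0,t_*]\subset[0,T]$,
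$$X\le1,\qquad\|r\|\le a^5B^{-5},\qquad\|f\|_{H^1}\le P. \tag{H}$$
These inequalities are strict at $t=0$. We will improve all three, so by continuity they hold on $[0,T]$.

**Consequences of (H).** Cauchy–Schwarz and $X\le1$ give
$$\sum_{d(n)>R}e^{d(n)/R}|\hat u(n)|\le B^{-\beta}|\mathcal F|^{1/2}\le N^{-7}. \tag{4.8}$$
There are $O(a^2R^4)$ points with $d\le R$. Therefore
$$\|r\|_{\mathbb A}\lesssim aR^2\cdot a^5B^{-5}+N^{-7}\lesssim1/L. \tag{4.9}$$
Also $\|f\|_{\mathbb A}\lesssim P\sqrt{\log R}$ and $\|v\|_{\mathbb A}\lessapprox a$. For $d\ge L$ we have $\omega\lesssim\rho$. For $d\le L$ we have $\omega\lesssim1+d$, and we estimate $f$, $v$ and $r$ separately. This yields
$$\|\omega\hat u\|_2+\|e^{d/R}\hat u\|_1\lessapprox1. \tag{4.10}$$
By (4.7) and Young's inequality, $G=\Pi\mathcal N(u)$ satisfies
$$\|\omega\hat G\|_2+\|\hat G\|_1\lessapprox1. \tag{4.11}$$

**Time oscillation.** Let $J\subset[0,t_*]$ be an interval of length at most one. For a function $y(t,x)$, define
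$$y^\sharp(n)=\sup_{t\in J}|\hat y(t,n)|+\int_J\big|(i\partial_t-|n|^2)\hat y(t,n)\big|\,dt .$$
The supremum is at most the value at one endpoint plus the integral. Minkowski's inequality, (4.10), (4.11) and (2.1) give
$$\|\omega u^\sharp\|_2+\|S^\sharp\|_1\lessapprox1,\qquad\|v^\sharp\|_1\lessapprox a. \tag{4.12}$$
The quantity $y^\sharp(n)$ bounds the supremum and the total variation of $e^{it|n|^2}\hat y(t,n)$ on $J$. One integration by parts therefore gives, for any quadruple,
$$\Big|\int_J\hat y_1(n_1)\overline{\hat y_2(n_2)}\hat y_3(n_3)\overline{\hat y_4(n_4)}\,dt\Big|\lesssim\langle\Omega\rangle^{-1}\prod_{j=1}^4y_j^\sharp(n_j). \tag{4.13}$$

Finally, for nonnegative sequences $F_j$ on $\mathcal F$,
$$\sum_{\text{quadruples}}\langle\Omega\rangle^{-1}\prod_jF_j(n_j)\lessapprox\prod_j\|F_j\|_2. \tag{4.14}$$
To see this, fix the value of $\Omega$. The sum of $\prod_jF_j(n_j)$ over that level set is at most a space-time Fourier coefficient of a product of four free waves. Hölder's inequality and (Q2) bound it by $P\prod_j\|F_j\|_2$. Summing $\langle\Omega\rangle^{-1}$ over $|\Omega|\lesssim N^4$ costs a logarithm.

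### 4.5. Creation of pairs

Quadruples with $n_2,n_4\in\mathcal S$ fall into five types.

* **Type 0:** $\nu\ne0$.
* **Type 1:** $\nu=0$ and $k_2=k_4=0$. Then all $k_j$ vanish.
* **Type 2:** $\nu=0$ and exactly one of $k_2,k_4$ vanishes. Then $k_1\cdot k_3=0$, so (A3) gives $\{k_1,k_3\}=\{k_2,k_4\}$. Up to the exchanges $1\leftrightarrow3$ and $2\leftrightarrow4$, the quadruple is
$$(zk+m,\ zk,\ n-m,\ n),\qquad k\in\Lambda,\quad m\ne0,\quad |n|\le R,$$
and $\Omega=2(zk+m-n)\cdot m$. Call it *short* if $|n|\le aL$.
* **Type 3:** $\nu=0$, $k_2,k_4\in\Lambda$, $k_1\ne k_3$ and $m_1\ne0$.
* **Type 4:** $\nu=0$, $k_2,k_4\in\Lambda$, and either $k_1=k_3$ or $m_1=0$.

In types 3 and 4 we have $m_2=m_4=0$, $m_3=-m_1$, and
$$|k_1-k_3|=|k_2-k_4|\le2P,\qquad\Omega=2\big(z(k_1-k_3)+m_1\big)\cdot m_1 .$$

**Lemma 9.** *Let $F\ge0$. The sum over types 0, 3 and short type 2 satisfies*
$$\sum\langle\Omega\rangle^{-1}F(n_1)S^\sharp(n_2)F(n_3)S^\sharp(n_4)\lessapprox L^{-1}\|F\|_2^2. \tag{4.15}$$
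*At each time, the sum over type 4 satisfies*
$$\sum F(n_1)|\hat S(n_2)|F(n_3)|\hat S(n_4)|\le(D+1)a^2\|F\|_2^2. \tag{4.16}$$

*Proof.* For type 0, use (4.3), (4.12) and Young's inequality.

For types 2 and 3, bound $F(n_1)F(n_3)$ by $\|F\|_2^2$. In type 3 there are $\lessapprox1$ choices of the $k_j$. For each choice, the term $n=0$ of (4.2) and the bound $|m_1|\le R^2$ give
$$\sum_{m_1}\langle\Omega\rangle^{-1}\lessapprox R^2/N\le1/L.$$
In short type 2, (4.12) gives
$$S^\sharp(zk)S^\sharp(n)\lessapprox a\langle n\rangle^{-1}\lesssim a^2L\langle n\rangle^{-2}=B\langle n\rangle^{-2}.$$
By (4.2), the sum of $\langle\Omega\rangle^{-1}S^\sharp(zk)S^\sharp(n)$ is then $\lessapprox BR^2/N$. This is at most $1/L$, because $BLR^2=R^3\le N$.

For type 4, fix $n_1$. If $k_1=k_3$, all four $k_j$ are equal and the quadruple is determined. If $m_1=0$, then $k_2,k_4\ne k_1$ and $(k_2-k_1)\cdot(k_4-k_1)=0$, so (A2) leaves at most $D$ choices. The same count holds with $n_3$ fixed. Since $|\hat S|\le a$ on $z\Lambda$, Cauchy–Schwarz proves (4.16). ∎

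There is no power of $P$ in (4.16). This matters because that constant will be exponentiated.

### 4.6. Frequency localization

We improve the bound on $X$ by an almost conservation argument. It is in the tradition of [B2, S], with an exponential weight as in [ST].

By (4.5) and symmetrization,
$$\frac d{dt}X^2=-\frac12\operatorname{Im}\sum_{\text{quadruples}}\mu\;\hat u(n_1)\overline{\hat u(n_2)}\hat u(n_3)\overline{\hat u(n_4)},\qquad\mu=\rho_1^2-\rho_2^2+\rho_3^2-\rho_4^2.$$
Here $\rho_j=\rho(d_j)$, and likewise $\omega_j=\omega(d_j)$. Call a quadruple *exceptional* if
$$(1+d_2)(1+d_4)<\theta/10,\qquad\theta:=\min\big(\max(d_1,d_3),L\big), \tag{4.17}$$
or if the same holds with $(1,3)$ and $(2,4)$ exchanged.

**Nonexceptional quadruples.** We claim that
$$|\mu|\lesssim L^{-1}\omega_1\omega_2\omega_3\omega_4. \tag{4.18}$$
Order the $d_j$ as $\delta_1\ge\delta_2\ge\delta_3\ge\delta_4$. By (4.7),
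$$\omega(\delta_1)^2\lesssim\frac{\omega_1\omega_2\omega_3\omega_4}{(1+\delta_3)(1+\delta_4)} .$$
If $\delta_1,\delta_2$ carry opposite signs in $\mu$, then (4.6) and $\delta_1-\delta_2\le2\delta_3$ give $|\mu|\lesssim\delta_3\,\omega(\delta_1)^2/L$. If they carry the same sign, then (4.6) and nonexceptionality give
$$|\mu|\lesssim\min(\delta_1,L)\,\omega(\delta_1)^2/L\lesssim(1+\delta_3)(1+\delta_4)\,\omega(\delta_1)^2/L .$$
This proves (4.18). By (4.12)–(4.14), these quadruples contribute $\lessapprox1/L$ to the increment of $X^2$ on $J$.

**Exceptional quadruples.** By symmetry we may assume (4.17). Then $|d_1-d_3|\le d_2+d_4\le\theta/5$. Hence $\rho_1$ and $\rho_3$ are comparable, and they dominate $\rho_2$ and $\rho_4$. By (4.6),
$$|\mu|\lesssim\rho_1\rho_3\le(\theta/L)\,\omega_1\omega_3\le\omega_1\omega_3. \tag{4.19}$$
Replace $\hat u(n_2),\hat u(n_4)$ by $\hat S(n_2),\hat S(n_4)$. By Young's inequality, (4.9) and (4.10), the error at each time is
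$$\lesssim\|\omega\hat u\|_2^2\,\|r\|_{\mathbb A}\big(\|u\|_{\mathbb A}+\|S\|_{\mathbb A}\big)\lessapprox1/L .$$
The remaining quadruples are among those classified in §4.5.

* In type 1, $\Omega=d_1^2-d_2^2+d_3^2-d_4^2\ge\theta^2/2\ge\theta$. So $|\mu|/\langle\Omega\rangle\lesssim\omega_1\omega_3/L$. By (4.13) and Young's inequality, the contribution on $J$ is $\lessapprox1/L$.
* Every type 2 quadruple satisfying (4.17) is short, since $d\ge1/a$ on $z\Lambda$. So types 0, 2 and 3 contribute $\lessapprox1/L$, by (4.13) and (4.15) with $F=\omega u^\sharp$.
* Type 4 contributes $\lesssim a^2\int_JX^2$, by (4.19) and (4.16) with $F=\rho|\hat u|$.

Summing over at most $T+1$ intervals gives
$$X(t)^2\le X(0)^2+P^C\,\frac{T+1}L+Ca^2\int_0^tX^2 .$$
By Gronwall's inequality and (4.1), $X^2\lessapprox1/B$. This improves the first bound in (H).

### 4.7. The packet follows the resonant system

**A corrector.** All frequencies of $\mathcal N(S)$ lie in $\mathcal F$. Expand $\Pi_1\mathcal N(S)$ by (4.5). The quadruples that occur have $n_1,n_2,n_3\in\mathcal S$ and $k_4\ne0$, so at least one of $n_1,n_2,n_3$ lies in $z\Lambda$. There are three cases.

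(i) *$\nu=0$ and $k_2\notin\{k_1,k_3\}$.* Then $k_1,k_2,k_3$ form a right angle at $k_2$. By (A3) none of them vanishes, and by (A1) $k_4\in\Lambda$. By (2.1), these terms and the diagonal terms of (4.5) add up to $(i\partial_t+\Delta)v$.

(ii) *$k_2\in\{k_1,k_3\}$, say $k_2=k_1$.* Since $n_1\ne n_2$, we have $k_1=k_2=0$ and $n_3=zk$ with $k\in\Lambda$. Put $m=n_1-n_2$, so that $0<|m|\le2R$ and $\Omega=-2m\cdot(zk-n_2)$. By (4.2) and (4.1),
$$\langle (zk)\cdot m\rangle\ge\frac{N}{P^C|m|},\qquad|m\cdot n_2|\le\frac{4R^3}{|m|}\le\frac{4N}{B^6|m|}.$$
Hence $|\Omega|^{-1}\lessapprox|m|/N$.

(iii) *$\nu\ne0$.* Then $|\Omega|\ge N^2/2$ by (4.3).

In cases (ii) and (iii) we thus have
$$|\Omega|^{-1}\lessapprox(1+|m_1|+|m_2|+|m_3|)/N .$$
Define
$$\zeta=\sum_{\text{(ii), (iii)}}\Omega^{-1}\hat S(n_1)\overline{\hat S(n_2)}\hat S(n_3)\,e^{in_4\cdot x}.$$
Then
$$(i\partial_t+\Delta)(v+\zeta)=\Pi_1\mathcal N(S)+E_1.$$
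Here $E_1$ is a sum of three expressions like $\zeta$, each with one factor $S$ replaced by $\pm(i\partial_t+\Delta)S$.

By (4.10), (4.11) and (2.1), both $y=S$ and $y=(i\partial_t+\Delta)S$ satisfy
$$\|y\|_{\mathbb A}+\|\Pi_0y\|_{H^1}\lessapprox1,\qquad\|\Pi_1y\|_{\mathbb A}\lessapprox a .$$
Recall that $m_j=0$ when $n_j\in z\Lambda$. Apply Young's inequality, placing the factor that carries $|m_j|$ in $\ell^2$ for the $L^2$ bounds, and using $|m_j|\le R$ for the $\mathbb A$ bound. This gives
$$\|\zeta\|+\|E_1\|\lessapprox a/N,\qquad\|\zeta\|_{\mathbb A}\lessapprox aR/N\le1/L. \tag{4.20}$$

**The error.** Put $w=\Pi_1r-\zeta$. The function $r-\Pi_1r$ has frequencies with $d>R$. So (4.8), (4.9) and (4.20) give
$$\|r-w\|\lessapprox a/N,\qquad\|w(0)\|\lessapprox a/N,\qquad\|w\|_{\mathbb A}\lessapprox1/L .$$
Using $\|\mathcal N(y)-\mathcal N(y')\|\lesssim(\|y\|_{\mathbb A}+\|y'\|_{\mathbb A})^2\|y-y'\|$, we obtain
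$$(i\partial_t+\Delta)w=\Pi_1\big[\mathcal N(S+w)-\mathcal N(S)\big]+E_2,\qquad\|E_2\|\lessapprox a/N. \tag{4.21}$$
Let $W=a/N+\sup_{[0,t_*]}\|w\|$. Equation (4.21) gives $\|w^\sharp\|_2\lessapprox W$ on each $J$.

Terms in which $w$ is multiplied by a real function do not change $\|w\|$. Hence
$$\frac12\frac d{dt}\|w\|^2=\operatorname{Im}\Big[\int S^2\bar w^2-2(S,w)^2\Big]+\operatorname{Im}\int\big(|w|^2-2\|w\|^2\big)S\bar w+\operatorname{Im}(E_2,w).$$
The last two terms are $\lessapprox W^2/L+aW/N$ in absolute value. The bracket equals
$$\sum_{\text{quadruples}}\overline{\hat w(n_1)}\hat S(n_2)\overline{\hat w(n_3)}\hat S(n_4)-\sum_n\hat S(n)^2\,\overline{\hat w(n)}^{\,2}.$$
Since $w=\Pi_1w$, the second sum has modulus at most $a^2\|w\|^2$, and only types 0, 3 and 4 occur in the first.

Apply (4.13) and Lemma 9, and sum over intervals. This gives
$$\|w(t)\|^2\le Ca^2\int_0^t\|w\|^2+P^C\Big[\frac{a^2}{N^2}+\frac1{a^2}\Big(\frac{W^2}L+\frac{aW}N\Big)\Big].$$
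By Gronwall's inequality and (4.1),
$$W^2\lessapprox\frac{a^2}{N^2}+\frac{W^2}B+\frac W{aN}.$$
The middle term can be absorbed, so $W\lessapprox1/(aN)$. Therefore
$$\|r\|\lessapprox\frac1{aN}\le a^5B^{-12}. \tag{4.22}$$
This improves the second bound in (H).

### 4.8. The energy of the background

Suppose $k_1+k_3=k_2$ with all $k_j\in\Lambda\cup\{0\}$. By (A3), one of $k_1,k_3$ vanishes and the other equals $k_2$. It follows that
$$\Pi_0(|S|^2S)=\Pi_0(|f|^2f)+2\|v\|^2f.$$
Consequently
$$(i\partial_t+\Delta)f=\Pi_0(|f|^2f)+\lambda(t)f+E_3,\qquad\lambda(t)\in\mathbb R,\quad\|E_3\|\lessapprox\|r\|\le a^5B^{-5}.$$
The quantity $\mathcal E(f)=\frac12\|f\|_{H^1}^2+\frac14\int|f|^4$ is conserved when $E_3=0$. Thus
$$\Big|\frac d{dt}\mathcal E(f)\Big|\le\big\|f-\Delta f+|f|^2f\big\|\,\|E_3\|\lessapprox Ra^5B^{-5}=a^3B^{-3}.$$
By (4.1), $\mathcal E(f)\le\mathcal E(\varphi)+1$ on $[0,t_*]$. For large $N$ this improves the third bound in (H).

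The bootstrap is now closed. In particular, (4.10) and (4.22) hold on $[0,T]$.

### 4.9. Removing the truncation

The function $\tilde U=e^{2it\|U(0)\|^2}U$ is smooth and solves $(i\partial_t+\Delta)\tilde U=\mathcal N(\tilde U)$.

If $n_1,n_2,n_3\in\mathcal F$ and $n_1-n_2+n_3\notin\mathcal F$, then $d_1+d_2+d_3>R^2$. By (4.10),
$$\|(1-\Pi)\mathcal N(u)\|_{\mathbb A}\le e^{-R}\,\|e^{d/R}\hat u\|_1^3\lessapprox e^{-R}.$$
This error is small enough to survive any instability of the background. The space $\mathbb A$ is a Banach algebra on which $e^{it\Delta}$ is isometric, and $\|u\|_{\mathbb A}\lessapprox1$. As long as $\|\tilde U-u\|_{\mathbb A}\le1$, Duhamel's formula and Gronwall's inequality give
$$\|\tilde U-u\|_{\mathbb A}\le\exp\big(P^C(T+1)-R\big)\le e^{L-R}\le N^{-7}.$$
By continuity, this bound holds on all of $[0,T]$.

Since $\hat f$ vanishes on $z\Lambda$, (4.22) now gives
$$\Big(\sum_{k\in\Lambda}\big|\widehat{\tilde U}(t,zk)-\hat v(t,zk)\big|^2\Big)^{1/2}\le\frac{P^C}{aN}+N^{-7}\le aN^{-1/2}.$$
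In the last step we used $a^2\ge N^{-1/3}$ and $P^C\le N^{1/24}$. Finally, $|\widehat{\tilde U}|=|\hat U|$ and $|\hat v(t,zk)|=a|c_k(a^2t)|$. This proves Proposition 4, and with it Theorems 1 and 2. ∎
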